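\documentclass[leqno]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{{\mathbf Z}}
\newcommand{\Q}{{\mathbf Q}}
\newcommand{\C}{{\mathbf C}}
\newcommand{\PP}{{\mathbf P}}
\newcommand{\UU}{{\mathbb U}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cQ}{{\mathcal Q}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\cY}{{\mathcal Y}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\bt}{{\mathbf t}}
\newcommand{\one}{{\mathbf 1}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\str}{str}
\DeclareMathOperator{\Disc}{Disc}

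\begin{document}
\title[Analytic torsion and Gromov--Witten invariants]
{$K3$ surfaces with involution, equivariant analytic torsion, and Gromov--Witten invariants of the mirror}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that Yoshikawa's analytic torsion invariant of $K3$ surfaces with involution is given by the genus one Gromov--Witten potential of the mirror quotient orbifold, for every deformation type that has a mirror. The conjecture of Bershadsky--Cecotti--Ooguri--Vafa follows along the Borcea--Voisin locus, for all Borcea--Voisin mirror pairs.
\end{abstract}
\maketitle

\section{Introduction}\label{sect:1}

Let $(X,\theta)$ be a $2$-elementary $K3$ surface of type $M$. Thus $\theta$ is an anti-symplectic involution, and $M$ is its invariant lattice. Write $r(M)$ for the rank of $M$ and $g=g(M)$ for the total genus of the fixed curve $X^\theta$. There are $75$ types \cite{Ni}. For $63$ of them, the orthogonal complement of $M$ in the $K3$-lattice splits off a hyperbolic plane:
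$$
M^\perp\cong\UU\oplus L.
$$
Then $L$ is again a type, called the \emph{mirror} of $M$ \cite{Vo}.

Using equivariant analytic torsion, Yoshikawa \cite{Y04} constructed an invariant $\tau_M(X,\theta)>0$. He proved its automorphy in \cite{Y04} for $r(M)\leq17$ and in \cite{Y12} for $r(M)\geq18$. The automorphic form was identified in \cite{Y13}, \cite{MY}. Moreover, let $\widetilde X_{(X,\theta,T)}$ be the Borcea--Voisin threefold, that is, the crepant resolution of $(X\times T)/\Z_2$ for an elliptic curve $T$. By \cite[Th.\,0.1]{Y17}, its BCOV invariant is
\begin{equation}\label{eq:BV}
\tau_{\rm BCOV}(\widetilde X_{(X,\theta,T)})=c\,\tau_M(X,\theta)^{-4}\,\|\eta(T)^{24}\|^2 .
\end{equation}
Here and below, $c$ denotes a non-zero constant which may change from line to line.

Bershadsky--Cecotti--Ooguri--Vafa \cite{BCOV} conjectured that such torsion invariants count curves of genus one on the mirror. For hypersurfaces in projective space this is proved in \cite{Zi}, \cite{FLY}, \cite{EFM}. For $\tau_M$ it is known when $\theta$ is an Enriques involution \cite{HM}, \cite{MP}, \cite{Ob}, \cite{AE}. We prove it for the other $62$ types, and we exclude the Enriques type from now on.

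Let $(S,\iota)$ be of the mirror type $L$. By \cite{Ni}, its fixed curve $C=C_1+\dots+C_g$ has exactly $g=g(M)$ components. Let $\cF_L(t)$, $t\in L\otimes\C$, be the genus one potential of the orbifold $[S/\iota]$. Let $\cQ_{ij}(t)$ be the genus zero two-point function of the twisted sectors $C_i$, $C_j$. (See Sect.\,\ref{sect:2}.) Let ${\mathcal K}_L\subset L\otimes{\mathbf R}$ be the Weyl chamber containing the invariant ample classes of $S$, and set
$$
K(w):=\la\im w,\im w\ra,\qquad
\cT_L:=\{w\in L\otimes\C;\ \im w\in{\mathcal K}_L,\ K(w)>2\}.
$$
Each $w\in\cT_L$ is the period of a $2$-elementary $K3$ surface $(X_w,\theta_w)$ of type $M$.

\begin{theorem}\label{thm:main}
The series $\cF_L(2\pi iw)$ and $\cQ_{ij}(2\pi iw)$ converge on $\cT_L$. There exist a holomorphic family $\varOmega(w)$ of period matrices of the fixed curves of $(X_w,\theta_w)$, a basis $v_1,\dots,v_g$ of $\C^g$ and a constant matrix $\varOmega_0$ such that
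\begin{align}
\varOmega(w)&=\varOmega_0+\frac1{2\pi i}\sum_{j,k}\cQ_{jk}(2\pi iw)\,v_j\,{}^tv_k,\label{eq:main0}\\
\tau_M(X_w,\theta_w)&=c\,\bigl|\exp4\cF_L(2\pi iw)\bigr|\,K(w)^{\frac{6-r(M)}4}\,(\det\im\varOmega(w))^{-1}.\label{eq:main1}
\end{align}
\end{theorem}

By \eqref{eq:main0}, the $A$-cycles defining $\varOmega$ are those which vanish at the cusp. So \eqref{eq:main1} says that $\exp(-8\cF_L)$ is the expansion at the cusp of Yoshikawa's automorphic form of weight $(r(M)-6,4)$. Together with \cite[Th.\,0.1]{MY}, this computes all the genus one invariants. For instance, in case (1) of that theorem,
$$
\exp\bigl(-2^{g+2}(2^g+1)\,\cF_L(2\pi iw)\bigr)=c\,\Psi_{M^\perp}(w)\,\chi_g(\varOmega(w))^8,
$$
where $\Psi_{M^\perp}$ is an explicit Borcherds product and $\chi_g$ is the product of the even theta constants.

Let $E$ be an elliptic curve. Let $\cF^{\rm BV}_L(w,\sigma)$ be the genus one potential of the Calabi--Yau orbifold $[(S\times E)/\Z_2]$ at the class $2\pi i(w+\sigma[{\rm pt}_E])$. Set $T_\sigma:=\C/(\Z+\sigma\Z)$.

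\begin{corollary}\label{cor:BCOV}
For $w\in\cT_L$ and $\im\sigma>0$,
$$
\tau_{\rm BCOV}(\widetilde X_{(X_w,\theta_w,T_\sigma)})
=c\,\bigl|e^{-\cF^{\rm BV}_L(w,\sigma)}\bigr|^4\,K(w)^{r(M)-6}(\det\im\varOmega(w))^4(\im\sigma)^{12}.
$$
\end{corollary}

This is the conjectured formula along the Borcea--Voisin locus (Remark~\ref{rem:norm}). We do not treat the deformations leaving that locus, whose mirrors are the twisted K\"ahler parameters. Nor do we determine the constants.

In genus zero, mirror theorems for certain Borcea--Voisin orbifolds and double covers were obtained by Schaug \cite{Sc} and Lee--Lian--Yau \cite{LLY}. The one-dimensional analogue of our theorem, for quotients of elliptic curves, is due to Satake--Takahashi \cite{ST}. Our proof rests on the fact that the twisted sectors of $[S/\iota]$ have age $1/2$. Deforming the quantum cohomology in these directions does not change $\cF_L$, but it produces enough idempotents for Getzler's relation to determine $\cF_L$.

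The sections are arranged as follows. In Sect.\,\ref{sect:2}, we describe $\tau_M$ and the potentials. In Sect.\,\ref{sect:3}, we restrict both to a wall of ${\mathcal K}_L$. In Sects.\,\ref{sect:4} and \ref{sect:5}, we prove \eqref{eq:main0} and \eqref{eq:main1} for double covers of $\PP^2$ and $\PP^1\times\PP^1$. In Sect.\,\ref{sect:6}, we deduce the general case. In Sect.\,\ref{sect:7}, we work out an example.

\section{The invariant $\tau_M$ and the Gromov--Witten potentials}\label{sect:2}

\subsection{The equation satisfied by $\tau_M$}
Write the vectors of $\Lambda:=M^\perp=\UU\oplus L$ as $(a,l,b)$, with square $l^2-2ab$. The map $w\mapsto e^w=(1,w,w^2/2)$ identifies the tube domain over the positive cone of $L$ with the period domain $\Omega^+_\Lambda$. The discriminant locus ${\mathcal D}_\Lambda$ is the union of the divisors $H_\delta=\{\la e^w,\delta\ra=0\}$, where $\delta\in\Lambda$ is a root, i.e., $\delta^2=-2$. If $\delta=(a,l,b)$ with $a\neq0$, then $H_\delta$ is given by $(w-l/a)^2=-2/a^2$, so $K\leq2$ on $H_\delta$. Hence the convex tube $\cT_L$ misses ${\mathcal D}_\Lambda$.

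Let $\omega_M=-dd^c\log K$ and $\omega_{{\mathcal A}_g}=-dd^c\log\det\im\varOmega$, and let $J_M$ be the period map of the fixed curves. By \cite[Th.\,5.2]{Y12}, we have the equation of currents on $\Omega^+_\Lambda$
\begin{equation}\label{eq:curv}
dd^c\log\tau_M=\tfrac{r(M)-6}4\,\omega_M+J_M^*\omega_{{\mathcal A}_g}-\tfrac14\delta_{{\mathcal D}_\Lambda}.
\end{equation}

We need a local form of \eqref{eq:curv}. Let $p\in\Omega_\Lambda^+$ be such that the system $\Delta_p$ of roots orthogonal to $p$ is $A_1$, $A_1^2$ or $A_2$. Near $p$ there is a family of $K3$ surfaces with rational double points and with an involution, whose fiber at $p$ has singularities of type $\Delta_p$. The family dominates the versal deformations of these singularities, so the involution acts trivially on their base spaces. Since it is anti-symplectic, its local form is as follows.
\begin{itemize}
\item At an $A_1$-point, it has an isolated fixed point, or the fixed curve has a node.
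\item At an $A_2$-point, it is $z\mapsto-z$ on $z^2=y^2-(x-x_1)(x-x_2)(x-x_3)$, and the functions $\la e^w,\delta\ra$, $\delta\in\Delta_p$, are the $x_i-x_j$ up to units.
\end{itemize}
The fixed curves thus form a flat family of reduced curves. Let $\Xi$ be a local frame of the determinant of the direct image of its dualizing sheaf, with $L^2$-norm $\|\Xi\|$. At general points of ${\mathcal D}_\Lambda$ the family is nodal, so $-dd^c\log\|\Xi\|^2=J_M^*\omega_{{\mathcal A}_g}$ there. By \eqref{eq:curv} and extension in codimension two,
\begin{equation}\label{eq:ph}
\log\tau_M+\tfrac{r(M)-6}4\log K+\log\|\Xi\|^2+\tfrac14\sum_{\delta\in\Delta_p/\pm1}\log|\la e^w,\delta\ra|^2
\end{equation}
is pluriharmonic near $p$.

\subsection{The potentials}
We use the orbifold Gromov--Witten theory of \cite{AGV}. Set $\cY:=[S/\iota]$. Its even Chen--Ruan cohomology, graded by complex degree, is
$$
H=H_0\oplus H_{1/2}\oplus H_1\oplus H_{3/2}\oplus H_2,\qquad H_1=L\otimes\C .
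$$
Here $H_{1/2}$ is spanned by the units $\one_i$ of the twisted sectors $C_i$, and $H_{3/2}$ by the dual basis $\one^i$ for the Poincar\'e pairing $(\cdot,\cdot)$. The ring $H$ is generated by $H_{1/2}$ and $H_1$. The odd cohomology is $H^1(C)$.

A twisted stable map to $\cY$ is an equivariant map to $S$ from a double cover $\widetilde\Gamma$ of its domain. Its class is $\beta:=\frac12[\widetilde\Gamma]\in\frac12L$. We define
\begin{align*}
\cF_L(t)&:=-\tfrac1{16}\la t,C\ra+\sum_{\beta\neq0}\la\ \ra_{1,0,\beta}\,e^{\la t,\beta\ra},\\
\cQ_{ij}(t)&:=\tfrac12\delta_{ij}\la t,C_i\ra+\sum_{\beta\neq0}\la\one_i,\one_j\ra_{0,2,\beta}\,e^{\la t,\beta\ra},
\qquad \cQ_L:=\sum_{i,j}\cQ_{ij}u_iu_j .
\end{align*}
The linear terms are the contributions of the constant maps. In genus one, $1/16$ is the integral of $\lambda_1$ over the component of $\overline M_{1,1}(B\Z_2)$ parametrizing connected covers. Maps with $\widetilde\Gamma$ disconnected and $\beta\neq0$ contribute nothing, because the invariants of $S$ vanish.

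The full genus one potential is annihilated by the Euler field and by the unit field. Hence its restriction to the points $\bt=t_0\one+\sum u_i\one_i+t$ of $H_{\leq1}$ is $\cF_L(t)$.

Let $*$ be the quantum product. Let ${\mathbb S}(\bt,z)=1+O(z^{-1})$ be the standard solution of $z\partial_\alpha{\mathbb S}={\mathbb S}\circ(\alpha*)$, so that ${\mathbb S}\one$ is the $J$-function. At $\bt=t\in H_1$,
\begin{equation}\label{eq:S}
{\mathbb S}=e^{t/z}\ \text{on}\ H_0\oplus H_1\oplus H_2,\qquad
{\mathbb S}\one_i=\one_i+z^{-1}\sum_j\cQ_{ij}\one^j,\qquad {\mathbb S}\one^i=\one^i .
\end{equation}

We use two facts on Fourier series freely. The domain of absolute convergence is a convex tube. If the sum extends holomorphically to a larger convex tube, then the series converges there.

\section{Restriction to a wall}\label{sect:3}

Call $d\subset S$ \emph{admissible} if it is an $\iota$-invariant smooth rational curve not contained in $C$. Its image in $S/\iota$ is a $(-1)$-curve, so $d$ survives in deformations and defines a wall of ${\mathcal K}_L$. It meets $C$ in two points, which lie on components $C_i$ and $C_j$, possibly with $i=j$. Let $s_d$ be the reflection in $d$, and set
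$$
L':=L\cap d^\perp,\qquad M':=(\UU\oplus L')^\perp,\qquad q:=e^{\la t,d\ra/2}.
$$
Put $\epsilon:=0$ if $\la d,L\ra\subset2\Z$, and $\epsilon:=1$ otherwise. Then $M'$ is a type with mirror $L'$, and $r(M')=r(M)+1$, $g(M')=g(M)-\epsilon$ (cf.\ \cite[Sects.\,1.3, 2.2]{Y13}).

\subsection{The potentials}
Contract $d$ and smooth the resulting double point equivariantly. We get a surface $(S',\iota')$ of type $L'$, whose fixed curve is obtained from $C$ by joining $C_i$ to $C_j$. The relative interior of the wall lies in ${\mathcal K}_{L'}$. Admissible curves disjoint from $d$ deform to admissible curves of $S'$. The following is an orbifold version of the formula of Abramovich--Bertram \cite{AB}.

\begin{proposition}\label{prop:GW}
Let $\cF^\circ$ and $\cQ^\circ$ be the parts of $\cF_L$ and $\cQ_L$ with $\beta\notin\Q d$. Then
\begin{align*}
\cF_L&=-\tfrac1{16}\la t,C\ra-\tfrac18\log(1-q^2)+\cF^\circ,\\
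2\cQ_L&=\sum_k\la t,C_k\ra u_k^2+(u_i-u_j)^2\log(1-q)+(u_i+u_j)^2\log(1+q)+2\cQ^\circ .
\end{align*}
The series $\cF^\circ$, $\cQ^\circ$ are $s_d$-invariant. Their restrictions to $\{\la t,d\ra=0,\ u_i=u_j\}$ are the parts of $\cF_{L'}$, $\cQ_{L'}$ of non-zero degree.
\end{proposition}

\begin{proof}
(Step 1) Both $S'$ and $S$ degenerate equivariantly to a union $S\cup_dZ$. For $S'$, the pair $(Z,d)$ is a quadric with a conic. For $S$, it is ${\mathbf F}_2$ with a section of square $2$. We apply the degeneration formula of \cite{AF} to the quotient stacks.

In both cases $-K_Z-d\sim d$, and the involution is trivial on the normal line of $d$ at its two fixed points. So all contact orders are positive integers. Consider a connected relative map to $[Z/\Z_2]$ of genus $h$ and total contact order $m\geq1$. Let it have $\nu$ twisted markings, $\ell_0$ untwisted contact points and $\ell_1$ twisted ones. The virtual dimension is
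$$
h-1+m+\ell_0+(\ell_1+\nu)/2,
$$
whereas the insertions have degree at most $\ell_0$. Hence only $h=\ell_1=\nu=0$, $m=1$ contributes, with a point condition on $d$. Such maps lift to $Z$. On the quadric, each of the two rulings contributes $1$. By deformation to the quadric, on ${\mathbf F}_2$ the fiber class and its sum with the $(-2)$-section contribute $1$ each.

It follows that, for certain relative invariants $N_\gamma$ of $(\cY,[d/\iota])$,
$$
\cF^\circ=\sum_{\gamma\neq0,\ \la\gamma,d\ra\geq0}N_\gamma\,e^{\la t,\gamma\ra}(1+q^2)^{\la\gamma,d\ra},
$$
and that the corresponding series for $S'$ is the same sum with $t\in L'\otimes\C$. Each term is $s_d$-invariant. Only finitely many $\gamma$ have a given projection to $L'\otimes\Q$, since $\gamma$ is effective. The same argument applies to $\cQ^\circ$.

(Step 2) Maps with $\beta\in\Q d\setminus\{0\}$ factor through $[d/\iota]$. We may assume that $\widetilde\Gamma$ is connected. It then has the same arithmetic genus as the domain, so the anti-invariant part of $H^*({\mathcal O}_{\widetilde\Gamma})$ vanishes. By the Euler sequence, we may therefore replace the normal bundle ${\mathcal O}_d(-2)$ by $N_0\oplus N_\infty$ in the obstruction bundle. Here $0,\infty\in d$ are the fixed points, $N_p\cong{\mathcal O}_d(-1)$, and $\iota$ acts on $N_p$ by $+1$ at $p$ and by $-1$ at the other fixed point.

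We localize as in the usual proof of the multiple cover formula, giving $N_p$ weight zero at $p$. A fixed locus then contributes only if the domain has a single non-contracted component. There are three cases.

If the two markings lie over $0$ and $\infty$, then $\widetilde\Gamma\to d$ is $x\mapsto x^k$ with $k$ odd. The deformations and the obstructions both have weights $\pm2/k,\pm4/k,\dots,\pm(k-1)/k$. The contribution is $q^k/k$.

Otherwise, an untwisted cover of $d$ of degree $m$ is attached to a contracted curve, say over $0$. After cancellation, the cover and the node give the factor
$$
\frac1m\cdot\frac{(-1)\cdot1\cdot(-1/m)}{1\cdot(-1)\cdot(1/m)}=-\frac1m .
$$
The numerator comes from $N_\infty|_0$, $T_0d$ and the automorphism at $\infty$. The denominator comes from the two extreme sections of $Td$ and the smoothing of the node. The contracted curve gives $1/2$ if it is rational with both markings, and $-\int\lambda_1=-1/16$ if it has genus one. So each of $0$, $\infty$ contributes $-q^{2m}/2m$ in the second case and $q^{2m}/16m$ in the third. Summing over $k$ and $m$ gives the logarithms.
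\end{proof}

Let $\cT'$ be the set of $w'\in\cT_{L'}$ with $\im w'$ in the relative interior of the wall. For $w\in\cT_L$, the midpoint $w'$ of $w$ and $s_dw$ lies in $\cT'$, and every point of $\cT'$ arises in this way. By the $s_d$-invariance,
\begin{equation}\label{eq:conv}
\text{if $\cF^\circ$ or $\cQ^\circ$ converges near $2\pi iw$, then it converges near $2\pi iw'$.}
\end{equation}

\subsection{The period matrix}

\begin{lemma}\label{lem:period}
Assume \eqref{eq:main0} for $L$. Near $w'\in\cT'$, one can choose $\Xi$ in \eqref{eq:ph} with $\|\Xi\|^2=\det\im\varOmega$. Moreover, \eqref{eq:main0} holds for $L'$, with a period matrix $\varOmega'$ such that
$$
\lim_{w\to w'}(-\log|\la w,d\ra|)^{-\epsilon}\det\im\varOmega(w)=c\,\det\im\varOmega'(w').
$$
\end{lemma}

\begin{proof}
The fixed curve of $S'$ has $g-\epsilon$ components, so $i=j$ if and only if $\epsilon=0$. In that case the Jacobians extend across $H_d$, where they are those of type $M'$. We take $\varOmega':=\varOmega|_{H_d}$ and apply Proposition~\ref{prop:GW}.

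If $\epsilon=1$, the fixed curve acquires a non-separating node on $H_d$. As $w\to w'$, the space of holomorphic $1$-forms tends to a subspace on which the Hodge form is semipositive, with kernel spanned by the dual of the vanishing cycle. By Proposition~\ref{prop:GW} and \eqref{eq:conv}, $\varOmega$ is unbounded. So the limit subspace contains a non-zero vector without $A$-periods. This vector is isotropic for the Hodge form. Hence the vanishing cycle is a combination of the $A$-cycles, and we may take it to be the first one.

By \cite[Ch.\,III]{Fay}, the normalized differentials then extend to a frame, and only the entry $\varOmega_{11}$ is singular, with a logarithmic singularity. The complementary block restricts to a period matrix $\varOmega'$ of the normalization, which is the fixed curve of type $M'$. Comparing the singular parts, we see that $v_i-v_j$ is a multiple of the first basis vector $e_1$. So the images of the $v_k$ in $\C^g/\C e_1$, with $v_i$ and $v_j$ identified, form a basis. With this basis, Proposition~\ref{prop:GW} gives \eqref{eq:main0} for $L'$ on $\cT'$, hence on $\cT_{L'}$.
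\end{proof}

\subsection{The invariant $\tau_M$}

\begin{proposition}\label{prop:tau}
Assume $r(L')\geq3$ or $\epsilon=0$. If $w'\in H_d$ lies on no other component of ${\mathcal D}_\Lambda$, then
$$
\lim_{w\to w'}\tau_M(w)\,\bigl(|\la w,d\ra|^2/K(w)\bigr)^{1/4}\,(-\log|\la w,d\ra|)^{\epsilon}=c\,\tau_{M'}(w').
$$
\end{proposition}

\begin{proof}
Let $\tau^\flat$ denote the limit, and set $\Lambda':=\UU\oplus L'$. Let $p\in H_d$ be as in \eqref{eq:ph}. If $\epsilon=0$, then $\Xi$ restricts to a frame $\Xi'$ for $M'$ with the same norm, and we put $\rho:=1$. If $\epsilon=1$, write $\Xi|_{H_d}=\omega\wedge\Xi'$, where $\Xi'$ is a frame for the curves normalized at the node belonging to $d$. Let $\rho$ be the residue of $\omega$ at this node. In both cases
$$
(-\log|\la w,d\ra|)^{-\epsilon}\|\Xi\|^2\to c\,|\rho|^2\|\Xi'\|^2 .
$$
So $\tau^\flat$ exists by \eqref{eq:ph}, and
$$
\log\tau^\flat+\tfrac{r(M')-6}4\log K+\log\|\Xi'\|^2+\log|\rho|^2+\tfrac14\sum_{\delta\in(\Delta_p\setminus\{\pm d\})/\pm1}\log|\la e^w,\delta\ra|^2
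$$
is pluriharmonic on $H_d$ near $p$.

If $\Delta_p$ is $A_1$ or $A_1^2$, then $\rho$ is a unit, and the remaining roots are those of $\Lambda'$ orthogonal to $p$. If $\Delta_p=A_2$, then $\epsilon=1$ and $\Lambda'$ has no such root. Let $H_d=\{x_1=x_2\}$. Near the cusp, $\omega$ is a unit times $dx/y$, so $\rho^2$ is a unit times $(x_1-x_3)^{-1}$. The singularities of the last two terms then cancel.

Comparing with \eqref{eq:ph} for $M'$, we see that $\psi:=\log(\tau^\flat/\tau_{M'})$ is pluriharmonic on $\Omega^+_{\Lambda'}$ outside codimension two, hence everywhere. It is invariant under the stabilizer of $d$, whose image has finite index in $O^+(\Lambda')$. If $r(L')\geq3$, the Baily--Borel boundary has codimension at least two, and $\psi$ is constant by the maximum principle.

Let $r(L')\leq2$. Then $\Lambda=\Lambda'\oplus\Z d$, so $\psi$ is $O^+(\Lambda')$-invariant. By \cite[Th.\,5.3]{Y12}, a power of $\tau_M$ is the product of the Petersson norms of a meromorphic automorphic form and of a Siegel modular form, and likewise for $\tau_{M'}$. By the proof given there, we can use the same Siegel modular form for both. For $\tau^\flat$, the automorphic form is replaced by its leading coefficient along $H_d$. Hence a multiple of $\psi$ is the logarithm of the modulus of a meromorphic automorphic form of weight zero. Its divisor is numerically trivial and is supported on the boundary, which is irreducible \cite[Rem.\,5.4]{Y12}. So the divisor is zero, and $\psi$ is constant.
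\end{proof}

\section{The cases $M=\la2\ra$ and $M=\UU(2)$: genus zero}\label{sect:4}

In Sects.\,\ref{sect:4} and \ref{sect:5}, $B$ is $\PP^2$ or $\PP^1\times\PP^1$, and $n:=K_B^2\in\{9,8\}$. The double covers of $B$ branched along smooth members of $|-2K_B|$ have type $M=\la2\ra$ or $\UU(2)$. We have $r(M)=10-n$ and $g=n+1$.

\subsection{A toric model of the mirror}\label{subsect:toric}
Let $\Delta\subset{\mathbf R}^2$ be the reflexive polygon of $-K_B$, and let $\nu$ run over the primitive inner normals of its edges. On $\Z^4=\{(p,i,j)\}$, $p\in\Z^2$, consider the linear forms $\ell_\nu=\la\nu,p\ra+i$ and $\ell_\infty=j$. Let ${\mathcal C}$ be the cone on which they are all non-negative. Set $o:=(0,1,1)$ and $N:=\Z^4/\Z o$, and let $N_0\subset N$ be the sublattice where $i+j$ is even.

The pyramid $\Pi:={\mathcal C}\cap\{i+j=2\}$ is a reflexive polytope in $N_0$. Let $\cR$ be the set of lattice points on its edges, and put $\cS:=\{b\in\Z^4;\,2b\in\cR\}$. Then $\#\cR=13+n$ and $\#\cS=n+1$. Choose a projective simplicial refinement $\Sigma$ of the face fan of $\Pi$ with rays $\cR$. Let $P$ be the toric orbifold of $(N_0,\Sigma)$, with toric divisors $D_m=\{X_m=0\}$, $m\in\cR$. The toric stack of $(N,\Sigma,\cR)$ is ${\mathcal P}=[P/\iota]$, where $\iota$ is an element of order two of the torus. It fixes each $D_{2b}$, $b\in\cS$, pointwise.

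For general constants $c_\ell$, define
$$
S:=\Bigl\{\sum_\ell c_\ell\prod_{m\in\cR}X_m^{\ell(m)}=0\Bigr\}\subset P,
$$
where $\ell$ runs over the $\ell_\nu$ and $\ell_\infty$. These monomials have no common zero, and $S$ misses the singular locus of $P$. So $S$ is a smooth $K3$ surface. The substack $\cY=[S/\iota]\subset{\mathcal P}$ is cut out by a globally generated line bundle of class $D:=\sum D_m$.

In the torus, $S$ has the equation $\zeta^2=\sum c'_\nu y^\nu$, and $\iota(\zeta)=-\zeta$. Consider the toric surface whose rays are the $n$ boundary points of $\Delta$. On it, the branch divisor is the toric boundary together with an elliptic curve meeting the boundary in $12-n$ points. Blowing up the $12$ nodes of this divisor gives $S/\iota$. Let $L$ be the type of $(S,\iota)$. We get the following.
\begin{itemize}
\item[(i)] $r(L)=10+n$, and the components of $C$ are the $C_b:=S\cap D_{2b}$, $b\in\cS$. One is elliptic and the others are rational. By \cite{Ni}, $|\det L|=2^{10-n}$.
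\item[(ii)] The $12$ exceptional curves give disjoint admissible curves, whose union with $C$ is connected.
\item[(iii)] These curves and the $C_b$ are the $S\cap D_m$. They generate $L$, since $L$ is generated by ${\rm Pic}(S/\iota)$ and the $C_b$.
\end{itemize}
Hence $H^2({\mathcal P},\C)\cong H_1$, and the restriction $H_{\rm CR}^*({\mathcal P})\to H$ is surjective. Dually, the push-forward $H\to H^*_{\rm CR}({\mathcal P})$ is injective.

\subsection{The twisted de Rham module}
Let $R=\bigoplus R_i$ be the anticanonical ring of $B$. It is spanned by the monomials $x^iy^p$, $p\in i\Delta$. Let $\vartheta_0,\vartheta_1,\vartheta_2$ be the logarithmic derivations in $x,y_1,y_2$. We call $F\in R_2$ \emph{non-degenerate} if the curve $Z_F:=\{F=0\}\subset B$ is smooth and transverse to all torus orbits. Let $X_F$ be the double cover $s^2+F=0$, and set
$$
V_F:=H^2(X_F,\C)_-\oplus H^1(Z_F,\C),\qquad \mu:=\dim V_F=14+3n .
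$$
For $\phi\in xR_{h-1}$, we define
$$
P_F(\phi):=(-1)^{\lceil h/2\rceil}\,\Gamma(h/2)\Bigl[\frac{\phi}{F^{h/2}}\,\frac{dy_1dy_2}{y_1y_2}\Bigr]\in V_F .
$$
For odd $h$, the bracket is the class in $H^2(X_F\setminus Z_F)_-=H^2(X_F)_-$. For even $h$, it is the residue on $Z_F$. The Gauss--Manin derivative of $P_F(\phi)$ in the direction $\dot F\in R_2$ is $P_F(\dot F\phi)$.

We apply Batyrev's description of the lowest weight part of the cohomology of an affine hypersurface \cite[Sects.\,4, 7--9]{Ba} to $F=0$ and to $s^2+F=0$. For non-degenerate $F$ it gives:
\begin{itemize}
\item[(B1)] The $\vartheta_jF$ form a regular sequence in $R$, and the image of $xR$ in $R/(\vartheta_jF)$ has dimension $\mu$.
\item[(B2)] $P_F\colon xR\to V_F$ is surjective, with kernel $xR\cap\sum_j(\vartheta_j+\vartheta_jF)R$.
\end{itemize}

Now let $W:=F+G$ with $G\in R_1$. Over the space of triples $(F,G,z)$, $F$ non-degenerate, consider the module
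$$
{\mathcal E}:=R[z]\big/\sum_j(z\vartheta_j+\vartheta_jW)R[z],
$$
and let $\cB\subset{\mathcal E}$ be the image of $xR[z]$. These modules are graded: $z$ has degree $1$, while $x$ and the coefficients of $G$ have degree $1/2$.

\begin{lemma}\label{lem:B}
Let $\phi_1=x,\phi_2,\dots,\phi_\mu\in xR$ be homogeneous elements giving a basis of the image in {\rm(B1)} at $F_*$. Then they form a basis of $\cB$, and $\cB$ is a direct summand of ${\mathcal E}$, for all $F$ in a Zariski neighborhood of $F_*$ and all $G$, $z$.
\end{lemma}

\begin{proof}
By (B1) and reduction of the degree in $x$, any homogeneous lift of a basis of $R/(\vartheta_jF)$ is a basis of ${\mathcal E}$. So the $\phi_\alpha$ span a direct summand contained in $\cB$. It suffices to show that $\cB$ has generic rank $\mu$. Fix $F$ and $z=1$. The operators $\partial_{\dot G}+\dot G$ define a connection on the coherent sheaf ${\mathcal E}/\cB$ over $R_1$, so this sheaf is locally free. At $G=0$ its rank is ${\rm rank}\,{\mathcal E}-\mu$ by (B2).
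\end{proof}

\subsection{The mirror isomorphism}
We give $\phi\in xR_{h-1}$ the shifted degree $(h-1)/2$ in $\cB$. Let ${\mathsf d}$ be the grading operator.

\begin{proposition}\label{prop:mirror}
We have $M^\perp\cong\UU\oplus L$. There exist an open set $O\subset R_2$ of non-degenerate elements, a flat isomorphism $\Theta\colon V_F\to H$ over $O$, a holomorphic unit $\varpi$ on $O$, a holomorphic map $\bt\colon O\times R_1\to H_{\leq1}$, and a graded isomorphism $\Psi\colon\cB\to H[z]$ over $O\times R_1$ with the following properties.
\begin{itemize}
\item[(1)] The components $t$, $u$, $t_0$ of $\bt$ are homogeneous in $G$ of degrees $0$, $1$, $2$.
\item[(2)] $\Psi(x)=\varpi\one$, and $(z\partial+\partial\bt\,*)\Psi(\phi)=\Psi(\phi\,\partial W)$ for $\phi\in xR$ and every vector field $\partial$ on $O\times R_1$.
\item[(3)] $\Theta P_F={\mathbb S}\Psi$ at $G=0$, $z=1$.
\item[(4)] For a suitable marking of $X_F$, we have $P_F(x)=c\,\varpi\,e^w$ with $w=t/2\pi i\in\cT_L$.
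\end{itemize}
\end{proposition}

\begin{proof}
(Step 1) We use the series of Borisov--Horja \cite{BH} and Iritani \cite{Ir}. Put $A:=\cR\cup\cS\cup\{o\}$, $D_o:=-D$, and $D_b:=0$ for $b\in\cS$. Write $\chi^{(p,i,j)}:=y^px^is^j$, and set
$$
\widetilde W:=\sum_{m\in A}a_m\chi^m,\qquad a_o=-1,\qquad a_{(0,0,2)}=1 .
$$
For $k\in{\mathcal C}\cap\Z^4$, define a series with values in $H^*_{\rm CR}({\mathcal P})$ by
$$
I(\chi^k):=\sum_\lambda(-1)^{\lambda_o}\prod_{m\neq o}a_m^{\lambda_m+D_m/z}
\prod_{m\in A}\frac{\prod_{e\leq0,\ e\in\lambda_m+\Z}(D_m+ez)}{\prod_{e\leq\lambda_m,\ e\in\lambda_m+\Z}(D_m+ez)}\ \one_\lambda .
$$
The sum is over those $\lambda\in\Q^A$ such that $\sum\lambda_mm=-k$, $\lambda_o\in\Z$, $\lambda_b\in\Z_{\geq0}$ for $b\in\cS$, and $\{m\in\cR;\,\lambda_m\notin\Z_{\geq0}\}$ spans a cone of $\Sigma$. The class $\one_\lambda$ is the unit of the sector $\sum\{-\lambda_m\}m\in N$, where $\{\cdot\}$ is the fractional part. As a power series in the $a_b$, $b\in\cS$, it has GKZ series as coefficients. They converge when $-\sum\log|a_m|\,D_m$ is deep in the ample cone.

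Multiplying the term of index $\lambda$ by $D_m+\lambda_mz$ turns $I(\chi^k)$ into $a_mI(\chi^{k+m})$. Indeed, the terms whose index leaves the allowed set vanish by the Stanley--Reisner relations. Since $\sum_{m\in A}D_m\otimes m=0$, we get
$$
z\partial_{a_m}I(\phi)=I(\chi^m\phi),\qquad I\bigl((z\vartheta+\vartheta\widetilde W)\phi\bigr)=0
$$
for $\phi\in R[s]$ and each logarithmic derivation $\vartheta$ in $x,y,s$. If $k$ is interior to ${\mathcal C}$, then $\lambda_o<0$, as one sees by applying a form $\ell$ which vanishes on the cone of $\lambda$. So $I(\chi^k)$ is divisible by $D$ in this case, and is the push-forward of a unique $H$-valued series.

(Step 2) Write $\widetilde W=s^2+s(G_0+a)+F_0+G_1$, where $G_0,G_1\in R_1$, $F_0\in R_2$ and $a\in\C$. Completing the square,
$$
\widetilde W=\Bigl(s+\frac{G_0+a}2\Bigr)^2+F+G-\frac{a^2}4,\qquad F:=F_0-\frac{G_0^2}4,\qquad G:=G_1-\frac{aG_0}2 .
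$$
Here $F$ is independent of $(a_b)_{b\in\cS}$ and is non-degenerate in general. The map $(a_b)\mapsto G$ is a linear isomorphism onto $R_1$.

Consider the functional $\phi\mapsto e^{a^2/4z}I(s\phi)$ on $R$. The relation for $\vartheta=s\partial_s$ gives $I(s\phi\,\partial_s\widetilde W)=0$ for $\phi\in R$. So the derivatives of the square do not contribute to the other relations. Hence this functional factors through ${\mathcal E}$. Its restriction to $\cB$ is the push-forward of an $H$-valued functional ${\mathbb I}$ with
\begin{equation}\label{eq:flat}
z\partial\,{\mathbb I}(\phi)={\mathbb I}(\phi\,\partial W).
\end{equation}
By (B2), ${\mathbb I}=\Theta P_F$ at $G=0$, $z=1$, for a linear map $\Theta\colon V_F\to H$. It is flat by \eqref{eq:flat}. By homogeneity and Taylor expansion in $G$,
\begin{equation}\label{eq:Taylor}
{\mathbb I}(\phi)=\sum_{k\geq0}\frac1{k!}\,z^{(h-k-1)/2-{\mathsf d}}\,\Theta P_F(\phi G^k),\qquad\phi\in xR_{h-1}.
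\end{equation}

(Step 3) The series $I(\chi^o)$ is $D$ times the $\cS$-extended $I$-function of the hypersurface $\cY\subset{\mathcal P}$. The defining line bundle is nef and is pulled back from the coarse space. By the mirror theorem \cite{CCIT1}, \cite[Sect.\,5]{CCIT2}, the restriction of this $I$-function lies on Givental's cone of $\cY$. It is homogeneous of degree zero, so it has no positive powers of $z$. Hence
\begin{equation}\label{eq:IJ}
{\mathbb I}(x)=\varpi\,{\mathbb S}(\bt,z)\one,
\end{equation}
where $\varpi$ and $\varpi\bt$ are the coefficients of $z^0$ and $z^{-1}$. Homogeneity gives (1).

Set $\Psi:={\mathbb S}(\bt,z)^{-1}{\mathbb I}$. Then (2) and (3) hold. Since $R_1$ generates $R$, (2) shows that $\Psi$ has values in $H[z]$. At $G=0$, $z=0$, its image is a subring containing the derivatives of $\bt$. In the large radius limit, these span $H_{1/2}\oplus H_1$, which generates $H$. So $\Psi$ is surjective at $G=0$, $z=0$ near this limit. As $\dim H=\mu$, Lemma~\ref{lem:B} and the grading show that $\Psi$ is an isomorphism. Then so is $\Theta$. The factorization ${\mathbb I}={\mathbb S}\Psi$ is obtained by finitely many steps of linear algebra, in order of increasing degree. So $\Psi$, and the quantum product on the image of $\bt$, are convergent.

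(Step 4) At $G=0$, the series \eqref{eq:IJ} is the $I$-function of $S\subset P$, and $X_F$ is the Batyrev mirror of $S$. By \cite[Th.\,6.9]{Ir} (see also \cite[Sects.\,7, 8]{Ue}), the mirror isomorphism for $S$ preserves the polarizations. It identifies the Mukai vectors of the classes restricted from $P$ with the lattice of vanishing cycles, and the period vector with a multiple of $\varpi e^{t/2\pi i}$. By (iii), these Mukai vectors form $\UU\oplus L$. The resulting isometric embedding $\UU\oplus L\subset M^\perp$ is onto, since the ranks and the determinants agree. This gives (4).

So far $F$ ranges over the polynomials of Step 2. Their periods fill an open set, so their orbits under ${\mathcal G}:={\rm Aut}^0(B)\times\C^*$ fill an open subset of $R_2$. The map $P_F$ is ${\mathcal G}$-equivariant. We therefore define ${\mathbb I}$ on a small open set $O$ by \eqref{eq:Taylor}. It satisfies \eqref{eq:flat}, and it factors through $\cB$ by (B2). The other assertions extend by equivariance.
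\end{proof}

\subsection{Proof of \eqref{eq:main0}}
Turning $a_m$ twice around the origin multiplies ${\mathbb I}|_{z=1}$ by $e^{4\pi iD_m}$. On $H_{1/2}\oplus H_{3/2}$, multiplication by an ample class has kernel and image $H_{3/2}$. Hence $\Theta^{-1}H_{3/2}\subset H^1(Z_F)$ is both the kernel and the image of the logarithm of a monodromy operator. So it is a rational Lagrangian subspace. We choose the $A$-cycles in its annihilator.

By Proposition~\ref{prop:mirror} (3) and \eqref{eq:S}, the classes $\omega_i:=\Theta^{-1}(\one_i+\sum_j\cQ_{ij}\one^j)$ form a basis of holomorphic $1$-forms with constant $A$-periods. Let $\kappa_{ij}$ be the cup product of $\Theta^{-1}\one_i$ and $\Theta^{-1}\one^j$. In the basis $\omega_i$, the differential of the period matrix is the matrix product $\kappa\,d\cQ$. So this product is symmetric.

The classes $C_i$ are pairwise non-proportional, so the linear terms of $\cQ$ force $\kappa$ to be diagonal. If an admissible curve joins $C_i$ to $C_j$, then $d\cQ_{ij}\neq0$ by Proposition~\ref{prop:GW}, and so $\kappa_{ii}=\kappa_{jj}$. By (ii), $\kappa$ is a non-zero scalar. This proves \eqref{eq:main0}. \qed

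\section{The cases $M=\la2\ra$ and $M=\UU(2)$: genus one}\label{sect:5}

\subsection{The derivative along an idempotent}
For semisimple quantum cohomology, the next formula is due to Dubrovin--Zhang \cite{DZ} and Givental \cite{Gi}. We need it for a single idempotent, in the presence of nilpotent and odd classes.

Let $\cF$ be the full genus one potential, $\nabla$ the flat connection, and ${\mathsf E}$ the Euler field. Set $T(y):=\str(y*)$, the supertrace on the whole Chen--Ruan cohomology. The computations are formal. They take place in power series in the coordinates of $H_{>1}$, over an algebraic closure of the fraction field of the Novikov ring with $t_0,u$ adjoined.

\begin{lemma}\label{lem:Getzler}
Let $e$ be an even idempotent vector field such that $e*$ has rank one. Define $h$, $\kappa$, $\xi$ and $u_y$ by
$$
h=(e,e),\qquad\kappa=e(h)/2h,\qquad\nabla_ee=\xi+\kappa e,\qquad y*e=u_ye .
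$$
Then
$$
e(\cF)=\tfrac1{24}\bigl(T(\xi)-\kappa\bigr)+\tfrac12r,\qquad r:=-\bigl(({\mathsf E}-u_{\mathsf E})*\xi,\xi\bigr)/h .
$$
\end{lemma}

\begin{proof}
We omit the sign $*$. Let $K_{vw}$ be the endomorphism given by the genus zero four-point function with $v,w$ inserted. Differentiating $ee=e$ gives $K_{ee}v=(1-2e)\nabla_ve$. Let $x,y$ be orthogonal to $e$, with $x$ even, and put $p:=(\xi,x)/h$, $\varsigma:=(\xi x,\xi)/h$. Differentiating $ey=0$ and using the symmetry of the four-point function, we get
\begin{gather*}
K_{ee}e=\xi-\kappa e,\qquad K_{ee}y=-\xi y+\frac{(\xi,y)}he,\qquad\nabla_xe=-\xi x-pe,\\
K_{ex}e=-\xi x+pe,\qquad K_{ex}y=\xi xy-\frac{(\xi x,y)}he .
\end{gather*}
Set $T'(v,w):=\str K_{vw}=(\nabla_vT)(w)$. We insert $(e,e,e,x)$ in Getzler's relation \cite{Ge}, written in the form $G_0+G_1=0$ of \cite{Liu}. The genus one part is
\begin{align*}
G_1&=-24\nabla^2\cF(e,x)-12(K_{ee}x)\cF+12(x\,K_{ee}e)\cF+36(e\,K_{ee}x)\cF\\
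&=-24\nabla^2\cF(e,x)+24(\xi x+pe)\cF=-24\,x(e\cF).
\end{align*}
The genus zero part is the following, where the second bracket is the five-point term:
\begin{align*}
G_0={}&\bigl[T'(K_{ee}e,x)+3T'(K_{ee}x,e)\bigr]-6\str(K_{ee}K_{ex})\\
&+\bigl[x(T(K_{ee}e))-T'(x,K_{ee}e)-3T(K_{ee}\nabla_xe)\bigr].
\end{align*}
The formulas above give
\begin{align*}
T'(K_{ee}x,e)&=-\varsigma-T(\xi^2x)-p\kappa-pT(\xi),\\
T(K_{ee}\nabla_xe)&=-\varsigma+T(\xi^2x)+p\kappa-pT(\xi),\\
\str(K_{ee}K_{ex})&=-2\varsigma-T(\xi^2x)-p\kappa .
\end{align*}
Hence $G_0=x(T(\xi)-\kappa)+12\varsigma$. So $\varphi:=e\cF-\frac1{24}(T(\xi)-\kappa)$ satisfies $x(\varphi)=\varsigma/2$. We also have $\one(\varphi)=0$, and ${\mathsf E}(\varphi)=-\varphi$ by homogeneity. Taking $x={\mathsf E}-u_{\mathsf E}\one$, we get $\varphi=r/2$.
\end{proof}

The quantity $r$ can be read off from an asymptotic solution. Let $\varepsilon=\sum_{k\geq0}\varepsilon_kz^k$ be a homogeneous linear form on $H$ with $\varepsilon_0\neq0$. Suppose that it is defined over a family to which ${\mathsf E}$ lifts, and that
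\begin{equation}\label{eq:eps}
\varepsilon_0(\alpha)=\varepsilon_0(e*\alpha),\qquad z(\nabla_y\varepsilon)(\alpha)=\varepsilon((y-u_y)*\alpha)
\end{equation}
for $y$ tangent to the family. Put $\hat e:=e/\sqrt h$. By the proof above, $\nabla_y\hat e=-(y-u_y)*\xi/\sqrt h$. Since $(\nabla_y\varepsilon)(\hat e)=0$, we have $\varepsilon_0=(\hat e,\cdot)$ after scaling by a constant. Then
$$
y(\varepsilon_1(\hat e))=\varepsilon_1(\nabla_y\hat e)=-(\nabla_y\varepsilon_0)(\xi)/\sqrt h=((y-u_y)*\xi,\xi)/h .
$$
The function $\varepsilon_1(\hat e)$ has degree $-1$. Taking $y={\mathsf E}$, we obtain
\begin{equation}\label{eq:rh}
r=\varepsilon_1(e)/\varepsilon_0(e),\qquad h=c\,\varepsilon_0(\one)^2 .
\end{equation}

\subsection{The critical points}
Fix a non-degenerate $F_*$, and elements $\phi_\alpha$ as in Lemma~\ref{lem:B}. Choose $G$ general with respect to $F_*$.

\begin{lemma}\label{lem:crit}
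For $F$ in a Zariski neighborhood of $F_*$, the function $W=F+G$ has exactly $\mu-2$ critical points $p_i$ in the torus, all non-degenerate. If moreover $F\in O$, they give idempotents $e_i$ as in Lemma~\ref{lem:Getzler}. The function $T$ vanishes on the complementary factor, and $\partial_{\dot F}\bt=\sum_i\dot F(p_i)e_i$ for $\dot F\in R_2$.
\end{lemma}

\begin{proof}
The differentials of the elements of $R_1$ span the cotangent spaces of ${\rm Spec}\,R$. So for general $G$, the critical points outside the vertex are non-degenerate and lie in the torus. Also $Z_G=\{G=0\}\subset B$ is smooth and transverse to $Z_F$. Eliminating $x$ identifies the critical points with the zeros of the logarithmic form $d\log(F/G^2)$ on $B$. Their number is
$$
\chi(B\setminus(Z_F\cup Z_G))=(12-n)+2n+2n=\mu-2 .
$$

By Proposition~\ref{prop:mirror} (2) and Lemma~\ref{lem:B}, the algebra $(H,*)$ is the quotient of $R$ by the annihilator of $x$ in $R/(\vartheta_jW)$. Under this identification, $\partial\bt$ is the class of $\partial W$. Hence $H=\bigoplus_i\C e_i\oplus H'$ with $\dim H'=2$.

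Two odd classes with non-zero pairing have as their product a non-zero even element of square zero. So the odd cohomology, which has dimension two, belongs to the factor $H'$, and $H'$ is local. This factor has superdimension zero, so $T$ vanishes on it. The point supporting $H'$ is the vertex, because $x$ is not a linear combination of the $\vartheta_jG$ for general $G$. The maximal ideal of $H'$ has square zero, so $R_2=R_1R_1$ maps to zero in $H'$.
\end{proof}

Set $h_i:=(e_i,e_i)$. For $j\neq i$, we have $(K_{e_ie_i}e_j,e_j)=-(\xi_i,e_j)=\frac12e_j(h_i)$. By symmetry this equals $\frac12e_i(h_j)$. Hence $T(\xi_i)-\kappa_i=-\frac12\sum_je_i(\log h_j)$. Writing $\partial=\partial_{\dot F}$, we deduce from the two lemmas that
\begin{equation}\label{eq:dF}
\partial\cF_L=\frac12\sum_ir_i\,\dot F(p_i)-\frac1{48}\sum_i\partial\log h_i .
\end{equation}

Let $\varepsilon^{i}$ be the linear form on ${\mathcal E}$ given by the formal stationary phase expansion at $p_i$ of
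$$
z^{-3/2}\int e^{(W-W(p_i))/z}\,\phi\,\frac{dx\,dy_1dy_2}{xy_1y_2}.
$$
Then $\varepsilon^i\circ\Psi^{-1}$ satisfies \eqref{eq:eps}, and ${\mathsf E}$ lifts to half the radial field in $G$. So $r_i$ and $h_i$ are given by \eqref{eq:rh}. In particular, by \eqref{eq:dF}, the derivatives of $\cF_L$ are algebraic over the ring of convergent Novikov series. Hence they are convergent. We may thus assume that $\cF_L$ converges on $t(O)$, and read \eqref{eq:dF} as an identity of holomorphic functions.

\subsection{The transcendental part of $d\cF_L$}
Let $a(F)$ be the determinant of the $A$-periods of the forms $P_F(\phi)$, where $\phi$ runs over a fixed basis of $xR_1$. Let $\Disc$ be the discriminant on $R_2$, which is an irreducible polynomial.

\begin{proposition}\label{prop:alg}
The $1$-form $d\cF_L-\frac{n-4}8\,d\log\varpi+\frac12\,d\log a$ on $O$ extends to a ${\mathcal G}$-invariant rational $1$-form on $R_2$, which is regular outside $\{\Disc=0\}$.
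\end{proposition}

\begin{proof}
We write $\equiv$ for equality modulo rational functions of $F$ which are regular at $F_*$. Use the frame $\phi_\alpha$, and expand $\Psi=\Psi_0+z\Psi_1+\cdots$. Expand the matrix of multiplication by $\dot F$ on the $\phi_\alpha$ as $\Gamma_0+z\Gamma_1+\cdots$. Set $U:=\Psi_1\Psi_0^{-1}$ and $\Gamma:=\partial\bt\,*=\Psi_0\Gamma_0\Psi_0^{-1}$.

The coefficients of $\varepsilon^i$ and the idempotents of $\cB/z\cB$ are algebraic functions of $F$, unramified and regular at $F_*$. So their symmetric expressions are $\equiv0$. By \eqref{eq:rh}, we get
$$
\sum_i\partial\log h_i\equiv-2(\mu-2)\,\partial\log\varpi,\qquad\sum_ir_i\dot F(p_i)\equiv-\tr(U\Gamma).
$$
The trace is a polynomial in $G$ of degree zero, so we compute it at $G=0$. There $\Psi_0$ is block diagonal, with blocks $\Psi^{(p)}$ in degree $p$, and $[{\mathsf d},\Gamma]=\Gamma$. The coefficient of $z$ in Proposition~\ref{prop:mirror} (2) gives
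$$
\partial\Psi_0\,\Psi_0^{-1}+[\Gamma,U]=\Psi_0\Gamma_1\Psi_0^{-1}.
$$
Multiplying by ${\mathsf d}$ and taking the trace, we obtain
$$
-\tr(U\Gamma)\equiv\sum_pp\,\delta_p,\qquad\delta_p:=\partial\log\det\Psi^{(p)}.
$$

By Proposition~\ref{prop:mirror} (2), (3) and \eqref{eq:S}, we have $\delta_0=\partial\log\varpi$ and $\delta_{1/2}=\partial\log a$. The cup products of the classes $P_F(\phi_\alpha)$ are regular functions of $F$. Their Gram determinants on the two summands of $V_F$ are units at $F_*$, and ${\mathbb S}$ is unipotent. Hence
$$
\delta_0+\delta_1+\delta_2\equiv0,\qquad\delta_{1/2}+\delta_{3/2}\equiv0 .
$$
By Proposition~\ref{prop:mirror} (4), $\Theta$ carries the cup product of $X_F$ to a multiple of the Mukai pairing. So $P_F(x)$ pairs non-trivially only with the basis element of degree $2$. That pairing is therefore a unit at $F_*$, and it equals $c\,\Psi^{(0)}\Psi^{(2)}$. Thus $\delta_0+\delta_2\equiv0$. Altogether $\sum p\,\delta_p\equiv-2\delta_0-\delta_{1/2}$, and \eqref{eq:dF} gives
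$$
\partial\cF_L\equiv\Bigl(\frac{\mu-2}{24}-1\Bigr)\partial\log\varpi-\frac12\partial\log a=\frac{n-4}8\,\partial\log\varpi-\frac12\partial\log a .
$$

So the $1$-form is rational, and it is regular at every non-degenerate $F_*$. It is ${\mathcal G}$-invariant, because $t$ is invariant and $\varpi$, $a$ change by constants. Every smooth $F$ has a non-degenerate ${\mathcal G}$-translate by Kleiman's transversality theorem. This proves the result.
\end{proof}

\subsection{Proof of \eqref{eq:main1}}
By \eqref{eq:curv}, there is a holomorphic function $\cF^{\rm an}$ on $\cT_L$ with
$$
4\,{\rm Re}\,\cF^{\rm an}=\log\tau_M+\tfrac{r(M)-6}4\log K+\log\det\im\varOmega .
$$
We must show that $f:=\cF_L(2\pi iw)-\cF^{\rm an}(w)$ is constant.

Let $\Xi_F$ be the exterior product of the forms used to define $a(F)$. Near a one-nodal $F$ with vanishing root $\delta$, the function $\Disc$ is a unit times $\la e^w,\delta\ra^2$. So by \eqref{eq:ph},
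$$
\log\tau_M+\tfrac{r(M)-6}4\log\|P_F(x)\|^2+\log\|\Xi_F\|^2+\tfrac18\log|\Disc F|^2
$$
is pluriharmonic on $R_2$ outside codimension two, hence on $R_2$. It changes by an additive constant when $F$ is rescaled, so it is constant. We have $\|P_F(x)\|^2=c\,|\varpi|^2K$ and $\|\Xi_F\|^2=c\,|a|^2\det\im\varOmega$. Since $r(M)=10-n$, it follows that
$$
d\cF^{\rm an}=\tfrac{n-4}8\,d\log\varpi-\tfrac12\,d\log a-\tfrac1{16}\,d\log\Disc .
$$
By Proposition~\ref{prop:alg}, $df$ defines a ${\mathcal G}$-invariant rational $1$-form on $R_2$ with poles at most along $\{\Disc=0\}$.

Let $d$ be one of the admissible curves in (ii), so that $\epsilon=1$. Let $w$ be a general point at which $\cF_L$ converges, and let $w'\in\cT'$ be the midpoint of $w$ and $s_dw$. By Proposition~\ref{prop:GW} and \eqref{eq:conv}, $\cF_L$ converges along the half-open segment from $w$ to $w'$. Moreover, $\cF_L+\frac18\log\la w,d\ra$ is holomorphic at $w'$. By Lemma~\ref{lem:period} and \eqref{eq:ph}, so is $\cF^{\rm an}+\frac18\log\la w,d\ra$. Hence $f$ is holomorphic at $w'$.

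The periods of smooth $F$ fill the complement of a divisor. Since $\epsilon=1$, a general point of $H_d$ is the period of a one-nodal $F$. Lifting a small perturbation of the segment to $R_2$, we see that $df$ is regular at a point of the irreducible hypersurface $\{\Disc=0\}$. So $df$ is a polynomial $1$-form on $R_2$. Being invariant under scaling, it is zero. This proves \eqref{eq:main1}, and the convergence of $\cF_L$ on $\cT_L$. \qed

\section{The mirror formula for $\tau_M$: the general case}\label{sect:6}

\subsection{Proof of Theorem~\ref{thm:main}}
Assume the theorem for $L$. Let $d$ be admissible, with $r(L')\geq3$ or $\epsilon=0$. By Lemma~\ref{lem:period}, \eqref{eq:main0} holds for $L'$. By Proposition~\ref{prop:GW} and \eqref{eq:conv},
$$
|\la w,d\ra|^{1/2}\,\bigl|\exp4\cF_L(2\pi iw)\bigr|\to c\,\bigl|\exp4\cF_{L'}(2\pi iw')\bigr|\qquad(w\to w'\in\cT').
$$
We take the limit in \eqref{eq:main1}, using Lemma~\ref{lem:period} and Proposition~\ref{prop:tau}. This gives \eqref{eq:main1} for $L'$ on $\cT'$, hence on $\cT_{L'}$.

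It remains to reach every $L$ by such steps. Let $(r,l,\delta)$ be Nikulin's invariants of $L$. By \cite{Ni}, \cite{Vo}, a mirror exists exactly when $r+l\leq20$ and $(r,l,\delta)\neq(14,6,0)$. Apart from the Enriques type, the types with a mirror and with $r+l=20$ are $(18,2,0)$ and $(10+k,10-k,1)$, $0\leq k\leq9$.

The types $(18,2,0)$ and $(19,1,1)$ were treated in Sects.\,\ref{sect:4} and \ref{sect:5}. On the surface of type $(19,1,1)$, choose nine of the curves in (ii) which join the ten components of $C$ in a tree. Use them one after another. Each step joins two different components, so $\epsilon=1$ and $M'=M\oplus\la-2\ra$. We thus obtain $(10+k,10-k,1)$ for $k=8,\dots,0$.

For $r+l\leq18$, we use descending induction on $r+l$. The lattice $L_1:=L\oplus\la-2\ra$ has invariants $(r+1,l+1,1)$, so the theorem holds for it. Let $(S,\iota)$ be very general of type $L_1$. A Weyl translate of the generator of $\la-2\ra$ is the class of an invariant smooth rational curve $d$. It satisfies $\la d,L_1\ra\subset2\Z$ and $L_1\cap d^\perp\cong L$.

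Suppose that $d\subset C$. Then its image in the rational surface $S/\iota$ has even intersection with every divisor, so it is the branch curve of a double cover. Since $C$ has a component of positive genus, $d\neq C$. So this cover induces a connected \'etale double cover of $S$, which is impossible. Hence $d$ is admissible with $\epsilon=0$, and the theorem holds for $L$. \qed

\subsection{Proof of Corollary~\ref{cor:BCOV}}
Consider an equivariant map $\widetilde\Gamma\to S\times E$, where the quotient of $\widetilde\Gamma$ has genus one. The maps with $\widetilde\Gamma$ disconnected contribute half of the genus one potential of $S\times E$. That potential is $-24\log\eta(\sigma)$.

If $\widetilde\Gamma$ is connected, the anti-invariant part of $H^*({\mathcal O}_{\widetilde\Gamma})$ vanishes. So the map to $E$ is constant, with value one of the four $2$-torsion points. It has neither deformations nor obstructions. Hence
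$$
\cF_L^{\rm BV}(w,\sigma)=4\cF_L(2\pi iw)-12\log\eta(\sigma).
$$
The result follows from \eqref{eq:BV} and \eqref{eq:main1}. \qed

\begin{remark}\label{rem:norm}
In the conjecture, as stated in the introduction of \cite{Y17}, the factor multiplying $|e^{-\cF^{\rm BV}_L}|^4$ is
$$
\|\omega\|^{2(3+h+\chi/12)}\,\|\partial_{t_1}\wedge\dots\wedge\partial_{t_h}\|^2 .
$$
Here $\omega$ is the normalized volume form, $h=h^{2,1}$, $\chi=12(r(M)-10)$, and the $t_i$ are the canonical coordinates. In our case these are $w$, $\sigma$, and the periods of $\omega$ over the cycles swept out by the exceptional curves over the $A$-cycles. Up to constants, $\|\omega\|^2=K\im\sigma$. The Gram determinant of the $(2,1)$-parts of the $\partial_{t_i}\omega$ is $K(\im\sigma)^{19-r(M)}(\det\im\varOmega)^4$. So this factor is the one in Corollary~\ref{cor:BCOV}.
\end{remark}

\section{The case $M^\perp=\UU\oplus\la2\ra$}\label{sect:7}

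Here $[S/\iota]$ is the square root stack of $\PP^2$ along a smooth sextic, and $w$ lies in the upper half-plane. Put $q:=e^{2\pi iw}$ and $J:=j(w)/1728$. The surface $X_w$ is the Inose surface \cite{In}
$$
y^2=x^3-3J^{2/3}x+2(J-1)+u+u^{-1},
$$
with the involution $y\mapsto-y$. Its fixed elliptic curve is birational to $Y^2=(1-3X)^2-4J^{-1}X^3$. Hence
$$
j(\varOmega(w))=\frac{j(w)\,(j(w)-1536)^3}{2^{18}\,(j(w)-1728)}.
$$
The Borcherds product of \cite{MY} is a modular form of weight $78$, whose only zero in the half-plane is a simple one on the orbit of $w=i$. So Theorem~\ref{thm:main} reads
$$
\exp\cQ_{11}=2^{-18}e^{2\pi i\varOmega(w)},\qquad
\exp(-24\cF_L)=2^{-18}E_6(w)\,\eta(w)^{144}\,\eta(\varOmega(w))^{24}.
$$
Expanding, we get
$$
\cQ_{11}=3\log q+648\,q+142884\,q^2+\cdots,\qquad
\cF_L=-\tfrac38\log q+\tfrac{324}8\,q^2+\cdots.
$$
These coefficients can be compared with classical counts. A general sextic has $324$ bitangents. Each gives two maps of degree one with ordered twisted markings, which accounts for $648$. The coefficient of $q^2$ in $\cF_L$ is $324$ times the contribution $1/8$ found for an invariant rational curve in Proposition~\ref{prop:GW}. Finally, $142884=2\cdot70956+3\cdot324$, where $70956$ is the number of conics five-fold tangent to the sextic \cite{Ga}.

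\begin{thebibliography}{99}

\bibitem{AE} Ab\'anades-Joglar, G., Eriksson, D. {\em Genus one mirror symmetry and surfaces with trivial first Chern class}, arXiv:2611.34594.

\bibitem{AB} Abramovich, D., Bertram, A. {\em The formula $12=10+2\times1$ and its generalizations: counting rational curves on ${\mathbf F}_2$}, Contemp. Math. {\bf 276} (2001), 83--88.

\bibitem{AF} Abramovich, D., Fantechi, B. {\em Orbifold techniques in degeneration formulas}, Ann. Sc. Norm. Super. Pisa {\bf 16} (2016), 519--579.

\bibitem{AGV} Abramovich, D., Graber, T., Vistoli, A. {\em Gromov--Witten theory of Deligne--Mumford stacks}, Amer. J. Math. {\bf 130} (2008), 1337--1398.

\bibitem{Ba} Batyrev, V.V. {\em Variations of the mixed Hodge structure of affine hypersurfaces in algebraic tori}, Duke Math. J. {\bf 69} (1993), 349--409.

\bibitem{BCOV} Bershadsky, M., Cecotti, S., Ooguri, H., Vafa, C. {\em Kodaira--Spencer theory of gravity and exact results for quantum string amplitudes}, Commun. Math. Phys. {\bf 165} (1994), 311--427.

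\bibitem{BH} Borisov, L., Horja, R.P. {\em On the better behaved version of the GKZ hypergeometric system}, Math. Ann. {\bf 357} (2013), 585--603.

\bibitem{CCIT1} Coates, T., Corti, A., Iritani, H., Tseng, H.-H. {\em A mirror theorem for toric stacks}, Compos. Math. {\bf 151} (2015), 1878--1912.

\bibitem{CCIT2} Coates, T., Corti, A., Iritani, H., Tseng, H.-H. {\em Some applications of the mirror theorem for toric stacks}, Adv. Theor. Math. Phys. {\bf 23} (2019), 767--802.

\bibitem{DZ} Dubrovin, B., Zhang, Y. {\em Bihamiltonian hierarchies in 2D topological field theory at one-loop approximation}, Commun. Math. Phys. {\bf 198} (1998), 311--361.

\bibitem{EFM} Eriksson, D., Freixas i Montplet, G., Mourougane, C. {\em On genus one mirror symmetry in higher dimensions and the BCOV conjectures}, Forum Math. Pi {\bf 10} (2022), e19.

\bibitem{FLY} Fang, H., Lu, Z., Yoshikawa, K.-I. {\em Analytic torsion for Calabi--Yau threefolds}, J. Differential Geom. {\bf 80} (2008), 175--259.

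\bibitem{Fay} Fay, J. {\em Theta functions on Riemann surfaces}, Lecture Notes in Math. {\bf 352}, Springer (1973).

\bibitem{Ga} Gathmann, A. {\em The number of plane conics that are five-fold tangent to a given curve}, Compos. Math. {\bf 141} (2005), 487--501.

\bibitem{Ge} Getzler, E. {\em Intersection theory on $\overline{\mathcal M}_{1,4}$ and elliptic Gromov--Witten invariants}, J. Amer. Math. Soc. {\bf 10} (1997), 973--998.

\bibitem{Gi} Givental, A. {\em Elliptic Gromov--Witten invariants and the generalized mirror conjecture}, in: Integrable systems and algebraic geometry, World Scientific (1998), 107--155.

\bibitem{HM} Harvey, J., Moore, G. {\em Exact gravitational threshold correction in the Ferrara--Harvey--Strominger--Vafa model}, Phys. Rev. D {\bf 57} (1998), 2329--2336.

\bibitem{In} Inose, H. {\em Defining equations of singular $K3$ surfaces and a notion of isogeny}, in: Proc. Int. Symp. Algebraic Geometry (Kyoto, 1977), Kinokuniya (1978), 495--502.

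\bibitem{Ir} Iritani, H. {\em Quantum cohomology and periods}, Ann. Inst. Fourier {\bf 61} (2011), 2909--2958.

\bibitem{LLY} Lee, T.-J., Lian, B.H., Yau, S.-T. {\em Mirror symmetry for singular double cover Calabi--Yau varieties: quantum test}, arXiv:2510.05470.

\bibitem{Liu} Liu, X. {\em Elliptic Gromov--Witten invariants and Virasoro conjecture}, Commun. Math. Phys. {\bf 216} (2001), 705--728.

\bibitem{MY} Ma, S., Yoshikawa, K.-I. {\em $K3$ surfaces with involution, equivariant analytic torsion, and automorphic forms on the moduli space IV}, Compos. Math. {\bf 156} (2020), 1965--2019.

\bibitem{MP} Maulik, D., Pandharipande, R. {\em New calculations in Gromov--Witten theory}, Pure Appl. Math. Q. {\bf 4} (2008), 469--500.

\bibitem{Ni} Nikulin, V.V. {\em Factor groups of groups of automorphisms of hyperbolic forms with respect to subgroups generated by $2$-reflections}, J. Soviet Math. {\bf 22} (1983), 1401--1476.

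\bibitem{Ob} Oberdieck, G. {\em Curve counting on the Enriques surface and the Klemm--Mari\~no formula}, arXiv:2305.11115.

\bibitem{ST} Satake, I., Takahashi, A. {\em Gromov--Witten invariants for mirror orbifolds of simple elliptic singularities}, Ann. Inst. Fourier {\bf 61} (2011), 2885--2907.

\bibitem{Sc} Schaug, A. {\em The Gromov--Witten theory of Borcea--Voisin orbifolds and its analytic continuations}, arXiv:1506.07226.

\bibitem{Ue} Ueda, K. {\em Mirror symmetry and $K3$ surfaces}, arXiv:1407.1566.

\bibitem{Vo} Voisin, C. {\em Miroirs et involutions sur les surfaces $K3$}, Ast\'erisque {\bf 218} (1993), 273--323.

\bibitem{Y04} Yoshikawa, K.-I. {\em $K3$ surfaces with involution, equivariant analytic torsion, and automorphic forms on the moduli space}, Invent. Math. {\bf 156} (2004), 53--117.

\bibitem{Y13} Yoshikawa, K.-I. {\em $K3$ surfaces with involution, equivariant analytic torsion, and automorphic forms on the moduli space II}, J. Reine Angew. Math. {\bf 677} (2013), 15--70.

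\bibitem{Y12} Yoshikawa, K.-I. {\em $K3$ surfaces with involution, equivariant analytic torsion, and automorphic forms on the moduli space III: the case $r(M)\geq18$}, Math. Z. {\bf 272} (2012), 175--190.

\bibitem{Y17} Yoshikawa, K.-I. {\em Analytic torsion for Borcea--Voisin threefolds}, in: Geometry, analysis and probability, Progr. Math. {\bf 310} (2017), 279--361.

\bibitem{Zi} Zinger, A. {\em The reduced genus $1$ Gromov--Witten invariants of Calabi--Yau hypersurfaces}, J. Amer. Math. Soc. {\bf 22} (2009), 691--737.

\end{thebibliography}
\end{document}
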